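# Sequential Riesz Balancing: Adaptive Minimax Rates for Linear Functionals under Minimal Sparsity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Generalized Riesz regression balances regressors on its own estimation sample, while the bias of a cross-fitted estimator depends on balance in the population. We introduce sequential Riesz balancing, which fits the representer and the regression jointly and controls their population imbalance. For every mean-square continuous linear functional with bounded nuisance functions, one estimator attains the rate $n^{-1/2}+\min(s_\alpha,s_\gamma)\log(np)/n$, where $s_\alpha$ and $s_\gamma$ are the two sparsity levels. It knows neither level, and either nuisance function may be arbitrary. No eigenvalue, curvature, or coefficient-norm condition is imposed. A more general bound includes approximation errors, and a second estimator attains that bound adaptively over arbitrary function classes. For the average treatment effect with sparsity polynomially below $\sqrt p$, we prove matching lower bounds, including the dependence on overlap, and obtain a necessary and sufficient condition for efficient inference.

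## 1 Introduction

Debiased estimators of causal and structural parameters depend on two nuisance functions, a regression and a Riesz representer. The standard analysis bounds their bias by the product of the two estimation errors (Chernozhukov et al., 2018).

Kato (2026) fits the representer under a Bregman divergence and proves that the fit balances chosen regressors on the estimation sample (Theorem 3.2 there). Theorem 6.5 of that paper gives a sparse rate under bounded regressors, an $\ell_1$ constraint, a restricted eigenvalue, curvature bounds, and $s_\alpha^2\log p\lesssim n$. Efficient inference follows when
$$s_\alpha^2\log(p\vee n)=o(n)\quad\text{and}\quad s_\alpha s_\gamma\log^2(p\vee n)=o(n).\tag{1}$$

The product condition can be avoided for particular parameters. For the Average Treatment Effect (ATE), Liu, Wang, and Wang (2023) obtain root-$n$ inference when either nuisance function has sparsity $o(\sqrt n/\log p)$, and they leave efficiency open. For the partial linear model, Gu (2026) and Hu and Simchi-Levi (2026) determine the minimax rate with two black-box learners and known error budgets. Gu also treats general linear functionals when the regression is the easier function, and the ATE when the representer is easier. Hu and Simchi-Levi list as open the sharp rates for other functionals and adaptation to unknown budgets.

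This study treats general linear functionals in both cases, without being told which case holds. The earlier arguments for an easy representer use the fact that treatment residuals have mean zero given the covariates. A general functional has no such structure. We replace it with fitted functions that are balanced in the population.

### 1.1 Setup

We observe $N=3n$ independent copies of $W=(X,Y)$ and write $\gamma_0(X)=\mathbb E[Y\mid X]$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L_2(P_X)$. For fitted functions, they integrate over a new $X$ only. The letter $C$ denotes a universal constant, unless stated otherwise, and may change between lines. Suprema and selections are assumed measurable.

**Parameter functional.** The target is $\theta_0=\mathbb E[m(W,\gamma_0)]$, where $m(W,\cdot)$ is linear. Its representer $\alpha_0$ satisfies $\mathbb E[m(W,f)]=\langle\alpha_0,f\rangle$.

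**Assumption 1.1.** There are known constants $A,B$ and a constant $C_m\le A$ such that $|\alpha_0|\le A$, $|\gamma_0|\le B$, $\operatorname{Var}(Y\mid X)\le B^2$, and $\mathbb E[m(W,f)^2]\le C_m^2\|f\|^2$ for all bounded $f$.

Taking $f=\alpha_0$ shows that $\|\alpha_0\|\le C_m$. Dividing $m$ by $A$ and $Y$ by $B$ reduces the problem to $A=B=1$. We use this normalization except where $A$ and $B$ are displayed.

**Orthogonal score.** Let $\psi(W;\alpha,\gamma)=m(W,\gamma)+\alpha(X)\{Y-\gamma(X)\}$. Then
$$\mathbb E[\psi(W;\alpha,\gamma)]-\theta_0=-\langle\alpha-\alpha_0,\gamma-\gamma_0\rangle.\tag{2}$$
Set $\psi_0=\psi(\cdot;\alpha_0,\gamma_0)-\theta_0$. The nonparametric efficiency bound is $V^*=\mathbb E[\psi_0^2]$.

**Remainder.** For approximation errors $\delta_\alpha,\delta_\gamma$ and stochastic errors $\epsilon_\alpha,\epsilon_\gamma$, define
$$\mathcal E=\delta_\alpha\delta_\gamma+\min\{\epsilon_\alpha^2+\delta_\alpha\epsilon_\gamma,\ \epsilon_\gamma^2+\delta_\gamma\epsilon_\alpha\}.\tag{3}$$
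This is the expression of Gu (2026) and Hu and Simchi-Levi (2026) for the partial linear model.

### 1.2 Contributions of This Study

**Population balance.** Theorem 3.1 controls imbalance in the population, where it enters the bias of a cross-fitted score. Corollary 3.2 balances $p$ regressors at the rate $\sqrt{\log p/n}$ without a model for the representer.

**Adaptive rates and inference.** Theorem 4.1 attains $n^{-1/2}+\mathcal E$ over families of models with finite pseudodimension, without knowledge of the best model. For sparse models, Corollary 4.3 weakens (1) to
$$\min(s_\alpha,s_\gamma)\log(np)=o(\sqrt n)\quad\text{and}\quad\max(s_\alpha,s_\gamma)\log(np)=o(n),\tag{4}$$
and removes all conditions on the design and the curvature. Proposition 4.4 gives a polynomial-time version under Kato's design conditions. Theorem 4.5 covers arbitrary classes.

**Optimality.** Theorem 5.1 gives matching lower bounds for the ATE and shows that (4) is necessary in the stated range.

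Sections 2 and 3 develop the procedure, and Sections 4 and 5 give the upper and lower bounds. The appendices contain the longer proofs and related work.

## 2 Sequential Riesz Balancing

The inputs are four finite lists of functions with values in $[-1,1]$. The nonempty lists $\mathcal L_\alpha,\mathcal L_\gamma$ contain candidates for the nuisance functions. The lists $\mathcal F_\alpha,\mathcal F_\gamma$ contain directions to be balanced and may be empty. Each list has positive weights $\pi(\cdot)$ with sum at most one.

### 2.1 Tests

A test assigns two directions $(u,v)$ to a pair of functions $(\alpha,\gamma)$. For each sign $\sigma\in\{-1,1\}$, we use the tests
$$\begin{aligned}
(u,v)&=(\alpha-a)\,(1,\sigma/2),&&a\in\mathcal L_\alpha,&\qquad (u,v)&=(\sigma f,0),&&f\in\mathcal F_\alpha,\\
(u,v)&=(\gamma-c)\,(\sigma/2,1),&&c\in\mathcal L_\gamma,&\qquad (u,v)&=(0,\sigma f),&&f\in\mathcal F_\gamma.
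\end{aligned}$$
Index the tests by $k$. The initial weight $w_{1,k}$ is one eighth of the weight of the corresponding list entry, so $\sum_kw_{1,k}\le1$.

**Lemma 2.1.** For any positive weights $w_k$, there are measurable functions $\alpha,\gamma$ with values in $[-1,1]$ such that, for all $x$ and all $y_1,y_2\in[-1,1]$,
$$\sum_kw_k\big[u_k(x)\{\alpha(x)-y_1\}+v_k(x)\{\gamma(x)-y_2\}\big]\le0.$$

*Proof.* Fix $x$. Let $p_1$ and $p_2$ be the total weights of the tests from $\mathcal L_\alpha$ and $\mathcal L_\gamma$. Then
$$F_1:=\sum_kw_ku_k=p_1\alpha+q_1\gamma+b_1(x),\qquad F_2:=\sum_kw_kv_k=p_2\gamma+q_2\alpha+b_2(x),$$
where $|q_1|\le p_2/2$ and $|q_2|\le p_1/2$. With $T$ denoting clipping to $[-1,1]$, consider
$$\alpha=T\{-(q_1\gamma+b_1)/p_1\},\qquad\gamma=T\{-(q_2\alpha+b_2)/p_2\}.$$
The composition of these maps is a contraction with constant $|q_1q_2|/(p_1p_2)\le1/4$. The solution is therefore unique, and it is measurable as a limit of iterates.

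The solution satisfies $\alpha=T(\alpha-F_1/p_1)$. Hence $F_1>0$ forces $\alpha=-1$, and $F_1<0$ forces $\alpha=1$. It follows that $F_1\cdot(\alpha-y_1)\le0$. The same argument applies to $F_2$. ∎

### 2.2 The Update and the Estimator

At round $t=1,\dots,n$, obtain $(\alpha_t,\gamma_t)$ from Lemma 2.1 with the weights $w_{t,k}$. Let $(u_{t,k},v_{t,k})$ be the resulting directions. After observing $W_t$, compute
$$z_{t,k}=(\alpha_tu_{t,k})(X_t)-m(W_t,u_{t,k})+v_{t,k}(X_t)\{\gamma_t(X_t)-Y_t\}-\tfrac15(u_{t,k}^2+v_{t,k}^2)(X_t)$$
and update
$$w_{t+1,k}=w_{t,k}\,Q(z_{t,k}/30),\qquad Q(z)=1+z+z^2/2>0.$$

Let $\bar\alpha$, $\bar\gamma$, and $\bar\psi$ be the averages over $t$ of $\alpha_t$, $\gamma_t$, and $\psi(\cdot;\alpha_t,\gamma_t)$. By (2), the bias of $\bar\psi$ on new observations is $-\mathsf b$, where
$$\mathsf b=\frac1n\sum_t\langle\alpha_t-\alpha_0,\gamma_t-\gamma_0\rangle.$$
We also write $r_\alpha^2=n^{-1}\sum_t\|\alpha_t-\alpha_0\|^2$ and define $r_\gamma$ likewise.

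Split the sample into three folds of size $n$. The first supplies the lists, the second runs the updates, and the average of $\bar\psi$ over the third is $\hat\theta_1$. Rotating the folds gives $\hat\theta_2$ and $\hat\theta_3$. The estimator is $\hat\theta=(\hat\theta_1+\hat\theta_2+\hat\theta_3)/3$.

## 3 Automatic Balancing in the Population

For $\nu\in(0,1)$ and a list entry $f$, let $\Lambda(f)=120\,n^{-1}\log\{16/(\nu\pi(f))\}$.

**Theorem 3.1 (Population balance).** Under Assumption 1.1, with probability at least $1-\nu$, the following inequalities hold for all list entries:
$$r_\alpha^2+\Big|\frac1n\sum_t\langle\alpha_t-a,\gamma_t-\gamma_0\rangle\Big|\le\|a-\alpha_0\|^2+\Lambda(a),\qquad a\in\mathcal L_\alpha,\tag{5}$$
$$r_\gamma^2+\Big|\frac1n\sum_t\langle\alpha_t-\alpha_0,\gamma_t-c\rangle\Big|\le\|c-\gamma_0\|^2+\Lambda(c),\qquad c\in\mathcal L_\gamma,\tag{6}$$
$$|\langle f,\bar\alpha-\alpha_0\rangle|\le\|f\|^2+\Lambda(f)\ \ (f\in\mathcal F_\alpha),\qquad|\langle f,\bar\gamma-\gamma_0\rangle|\le\|f\|^2+\Lambda(f)\ \ (f\in\mathcal F_\gamma).\tag{7}$$

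*Proof.* Let $\mathbb E_t$ denote expectation given the observations before round $t$. Define
$$\Delta_{t,k}=\langle u_{t,k},\alpha_t-\alpha_0\rangle+\langle v_{t,k},\gamma_t-\gamma_0\rangle,\qquad H_{t,k}=\|u_{t,k}\|^2+\|v_{t,k}\|^2.$$
We omit the indices where possible. The Riesz identity gives $\mathbb E_tz=\Delta-H/5$.

The first three terms of $z$ have $L_2$ norm at most $2\|u\|+\sqrt5\|v\|\le3\sqrt H$. Since $u^2+v^2\le5$, the last term has norm at most $\sqrt{H/5}$. Thus $\mathbb E_tz^2\le12H$. With $\tau=1/30$, we obtain
$$\mathbb E_tQ(\tau z)\le1+\tau\Delta,\qquad\mathbb E_tQ(-\tau z)\le\exp\{-\tau(\Delta-\tfrac25H)\}.$$

Apply Lemma 2.1 with $(y_1,y_2)=(\alpha_0(x),\gamma_0(x))$ and integrate over $x$. This gives $\sum_kw_{t,k}\Delta_{t,k}\le0$, so the first inequality implies $\mathbb E\sum_kw_{n+1,k}\le1$. The second implies $\mathbb EM_k\le1$ for
$$M_k=\prod_tQ(-\tau z_{t,k})\exp\{\tau(\Delta_{t,k}-\tfrac25H_{t,k})\}.$$
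By Markov's inequality, both $\sum_kw_{n+1,k}$ and $\sum_kw_{1,k}M_k$ are at most $2/\nu$ with probability at least $1-\nu$. Because $Q(z)Q(-z)=1+z^4/4\ge1$, on this event
$$\exp\Big\{\tau\sum_t(\Delta_{t,k}-\tfrac25H_{t,k})\Big\}\le\frac{M_kw_{n+1,k}}{w_{1,k}}\le\Big(\frac2{\nu w_{1,k}}\Big)^2.$$
Therefore $n^{-1}\sum_t(\Delta_{t,k}-\frac25H_{t,k})\le\Lambda/2$ for every test. This proves (7).

For a test from $\mathcal L_\alpha$, we have $\frac25H=\frac12\|\alpha_t-a\|^2$, and hence
$$2(\Delta-\tfrac25H)=\|\alpha_t-\alpha_0\|^2-\|a-\alpha_0\|^2+\sigma\langle\alpha_t-a,\gamma_t-\gamma_0\rangle.$$
Using both signs proves (5). The proof of (6) is symmetric. ∎

When $a=\alpha_0$, the second term of (5) is exactly $|\mathsf b|$, and its bound does not involve the complexity of $\gamma_0$. Inequality (6) gives the reverse statement for the same fitted score.

**Corollary 3.2 (Regressor balance).** Suppose that $|\phi_j|\le1$ for $j\le p$ and $\lambda=\sqrt{\log(2p)/n}\le1$. Take $\mathcal F_\alpha=\{\lambda\phi_j\}_{j\le p}$ with equal weights. Then, with probability at least $1-\nu$,
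$$\max_j|\langle\bar\alpha,\phi_j\rangle-\mathbb E[m(W,\phi_j)]|\le C\lambda\{1+\log(1/\nu)\}.$$

*Proof.* Divide (7) by $\lambda$. ∎

## 4 Convergence Rate Analysis

### 4.1 Models with Finite Pseudodimension

The pseudodimension of a class $\mathcal A$ is the largest number of pairs $(x_i,y_i)$ on which the indicators $\mathbb 1\{a(x_i)>y_i\}$, $a\in\mathcal A$, realize every binary pattern.

For each nuisance function, fix a finite family of models with values in $[-1,1]$. Give the models positive weights with sum at most one, and include the model $\{0\}$ with weight $1/8$. A model with pseudodimension at most $d$ and weight $\pi$ has stochastic error $\epsilon$ defined by
$$\epsilon^2=\{(d+1)\log(2n)+\log(1/\pi)\}/n.$$

On the first fold, retain one member $a$ of each model for every distinct vector $(\lceil na(X_i)\rceil)_{i\le n}$. Divide the weight of the model equally among its retained members. These members form $\mathcal L_\alpha$ and $\mathcal L_\gamma$.

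**Theorem 4.1 (Adaptive oracle inequality).** Suppose that Assumption 1.1 holds. Take any representer model $\mathcal A$ and regression model $\mathcal G$ from the families, with stochastic errors $\epsilon_\alpha,\epsilon_\gamma$. Let $\delta_\alpha\ge\inf_{a\in\mathcal A}\|a-\alpha_0/A\|$ and $\delta_\gamma\ge\inf_{c\in\mathcal G}\|c-\gamma_0/B\|$. On the original scale,
$$\mathbb E\|\bar\alpha-\alpha_0\|^2\le A^2(\delta_\alpha^2+C\epsilon_\alpha^2),\qquad\{\mathbb E(\hat\theta-\theta_0)^2\}^{1/2}\le CB\Big(\frac{C_m}{\sqrt n}+A\mathcal E\Big).$$

Appendix A contains the proof. The estimator does not depend on the choice of $(\mathcal A,\mathcal G)$, so the bounds may be minimized over that choice. The theorem covers bounded ReLU networks with no condition on the complexity of the class induced by $m$.

### 4.2 Asymptotic Normality

The law and the models may change with $n$, while $A$ and $B$ remain fixed.

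**Theorem 4.2.** In the setting of Theorem 4.1, suppose that $\sqrt n\,\mathcal E\to0$.

1. Suppose that $\delta_\alpha+\epsilon_\alpha+\delta_\gamma+\epsilon_\gamma\to0$, that $V^*$ is bounded away from zero, and that $\psi_0$ has a bounded moment of some fixed order above two. Then
$$\sqrt N(\hat\theta-\theta_0)=N^{-1/2}\sum_i\psi_0(W_i)+o_P(1),$$
and $\sqrt{N/V^*}(\hat\theta-\theta_0)\Rightarrow\mathcal N(0,1)$. The sample variance of the cross-fitted scores is consistent for $V^*$.
2. Suppose instead that $|Y|$ and $|m(W,f)|/\|f\|_\infty$ are uniformly bounded, and that the conditional variance of $\bar\psi$ is bounded away from zero with probability tending to one. Then $\hat\theta_1$, studentized on its evaluation fold, is asymptotically standard normal.

Part 2 does not require both nuisance estimates to be consistent. Appendix A proves both parts.

### 4.3 Sparse Models

Let $\phi=(\phi_1,\dots,\phi_p)^\top$ be any measurable dictionary. Consider
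$$\alpha_\beta(x)=h(x,\phi(x)^\top\beta),\qquad\gamma_\rho(x)=\phi(x)^\top\rho,$$
clipped to $[-A,A]$ and $[-B,B]$, where $h(x,\cdot)$ is nondecreasing. Every compatible link in Kato (2026) has this form after monotone extension beyond its domain. For each nuisance function, use one model for each support $S$, with weight $\frac12(2p)^{-|S|}$. These weights sum to less than $7/8$.

**Corollary 4.3 (Minimal sparsity).** Suppose that Assumption 1.1 holds and that $\alpha_0$ and $\gamma_0$ are $s_\alpha$-sparse and $s_\gamma$-sparse, with $s_\alpha,s_\gamma\ge1$. Either level may be infinite, meaning that the function is unrestricted. Then
$$\mathbb E\|\bar\alpha-\alpha_0\|^2\le CA^2\frac{s_\alpha\log(2np)}n,$$
$$\{\mathbb E(\hat\theta-\theta_0)^2\}^{1/2}\le CB\Big\{\frac{C_m}{\sqrt n}+A\,\frac{\min(s_\alpha,s_\gamma)\log(2np)}n\Big\}.$$
Under (4) and the conditions on $V^*$ and $\psi_0$ in Theorem 4.2(1), $\hat\theta$ is asymptotically normal with variance $V^*$.

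*Proof.* We show that the model with support $S$ has pseudodimension at most $|S|$. Given $|S|+1$ pairs $(x_i,y_i)$, choose $\xi\neq0$ with $\sum_i\xi_i\phi_S(x_i)=0$. Suppose that $\beta$ realizes the pattern $\mathbb 1\{\xi_i>0\}$ and $\beta'$ realizes its complement. Monotonicity gives $\xi_i\phi(x_i)^\top(\beta-\beta')>0$ whenever $\xi_i\ne0$. Summing over $i$ gives a contradiction.

Thus a support of size at most $s$ has $\epsilon^2\le Cs\log(2np)/n$. If $\delta_\alpha=0$, then $\mathcal E\le\epsilon_\alpha^2$ for every regression model, and the symmetric statement also holds. Apply Theorems 4.1 and 4.2. ∎

The bound $A$ is the only constant in the representer rate. For the ATE with propensity scores in $[\eta,1-\eta]$, it gives the factor $\eta^{-1}$ in the $L_2$ error for every link. At a fixed restricted eigenvalue, Kato's bound for the $\ell_1$-penalized estimator has the factor $\eta^{-3}$ for the unnormalized Kullback–Leibler generator and $\eta^{-4}$ for the binary one, both with unit shift.

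### 4.4 A Polynomial-Time Version

The estimator in Corollary 4.3 enumerates supports. When accurate pilot coefficients are available, $O(p)$ tests suffice.

Suppose that $|\phi_j|\le1$ and $\lambda=\sqrt{\log(2p)/n}\le1$. Let $\hat\alpha=h(\cdot,\phi^\top\hat\beta)$ and $\hat\gamma=\phi^\top\hat\rho$ be first-fold estimates with values in $[-1,1]$. Suppose that the first two derivatives of $h(x,\cdot)$ are bounded by $L$ on an interval containing the fitted index and, when it exists, the true index. Let $\dot h(x)$ be the first derivative at $\phi(x)^\top\hat\beta$. Use equal weights on the lists
$$\mathcal L_\alpha=\{\hat\alpha\},\quad\mathcal L_\gamma=\{\hat\gamma\},\quad\mathcal F_\alpha=\{\lambda\phi_j\}_{j\le p},\quad\mathcal F_\gamma=\{\lambda\dot h\phi_j/L\}_{j\le p}.$$

**Proposition 4.4.** Under Assumption 1.1, with probability at least $1-\nu$,
$$|\mathsf b|\le C_{L,\nu}\{n^{-1}+\lambda\|e\|_1+\|\phi^\top e\|^2\}.$$
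This holds for $e=\hat\beta-\beta_0$ if $\alpha_0=h(\cdot,\phi^\top\beta_0)$, and for $e=\hat\rho-\rho_0$ if $\gamma_0=\phi^\top\rho_0$.

*Proof.* In the first case, write
$$\mathsf b=\frac1n\sum_t\langle\alpha_t-\hat\alpha,\gamma_t-\gamma_0\rangle+\langle\hat\alpha-\alpha_0,\bar\gamma-\gamma_0\rangle.$$
By (5), the first term is at most $L^2\|\phi^\top e\|^2+\Lambda(\hat\alpha)$ in absolute value. Taylor's theorem gives $|\hat\alpha-\alpha_0-\dot h\phi^\top e|\le L(\phi^\top e)^2/2$. By (7), $\max_j|\langle\dot h\phi_j,\bar\gamma-\gamma_0\rangle|\le C_{L,\nu}\lambda$. Together with $|\bar\gamma-\gamma_0|\le2$, these bounds control the second term. The second case uses (6) and (7) in the same way and has no Taylor remainder. ∎

Under its design conditions, Kato's Theorem 6.5 and its proof give $\|e\|_1=O_P(s_\alpha\lambda)$ and $\|\phi^\top e\|^2=O_P(s_\alpha\lambda^2)$. Whenever the pilot for the sparser function has these rates, the error of $\hat\theta$ is $O_P(n^{-1/2}+\min(s_\alpha,s_\gamma)\log(2p)/n)$.

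The equations in Lemma 2.1 can be solved by checking nine cases, since each coordinate is $-1$, $1$, or interior. If $m$ evaluates its argument at a bounded number of points, the cost after the pilots is $O(n^2p)$ arithmetic operations.

### 4.5 Arbitrary Function Classes

We now allow finite families of arbitrary classes with values in $[-1,1]$. Let $\hat\alpha,\hat\gamma$ be pilots with values in $[-1,1]$, obtained from independent data and treated as fixed. Write $P_n,P_n',P_n''$ for the averages over the three folds.

**Assumption 4.1 (Localized bounds).** There is a constant $B_m$ with $|m(W,f)|\le B_m\|f\|_\infty$. Each class has a known radius $\epsilon(\cdot)$ such that, with probability at least $1-\nu$, the following hold for all classes $\mathcal A$ and $\mathcal G$ in the families:
$$|P_n[f\gamma_0]-P_n'[fY]|\le P_nf^2+P_n'f^2+\epsilon(\mathcal A)^2,\qquad f\in\mathcal A-\hat\alpha,$$
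$$|P_n[f\alpha_0]-P_n'[m(W,f)]|\le P_nf^2+P_n'f^2+\epsilon(\mathcal G)^2,\qquad f\in\mathcal G-\hat\gamma.$$

These are the standard inequalities of local Rademacher theory. For bounded outcomes, the radii are of the order of the critical radii of the translated classes and their images under $m$, with a union-bound term over the families (Wainwright, 2019, Chapter 14).

**Theorem 4.5 (Adaptation over arbitrary classes).** Suppose that Assumptions 1.1 and 4.1 hold and $n\ge144$. There is an estimator $\tilde\theta$, constructed from the data, pilots, classes, and radii alone, with the following property.

Take any $\mathcal A,\mathcal G$ from the families, with radii $\epsilon_\alpha,\epsilon_\gamma$. Suppose that some $a\in\mathcal A$ and $c\in\mathcal G$ satisfy $\|a-\alpha_0\|\le\delta_\alpha$ and $\|c-\gamma_0\|\le\delta_\gamma$, and that
$$\|\hat\alpha-\alpha_0\|\le C_0(\delta_\alpha+\epsilon_\alpha),\qquad\|\hat\gamma-\gamma_0\|\le C_0(\delta_\gamma+\epsilon_\gamma).$$
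Then, with probability at least $1-2\nu$,
$$|\tilde\theta-\theta_0|\le C\nu^{-1}(n^{-1/2}+\mathcal E),$$
where $C$ depends only on $C_0$.

The pilot conditions are the usual oracle inequalities for least squares with model selection. Appendix B gives the construction and proof.

## 5 Minimax Optimality for the ATE

Let $X=(D,Z)$ and $m(W,f)=f(1,Z)-f(0,Z)$. Suppose that $Y\in\{-1,1\}$ and that the propensity score $e_0(Z)$ lies in $[\eta,1-\eta]$, where $\eta\le1/4$. Assumption 1.1 holds with $A=1/\eta$, $B=1$, and $C_m^2=2/\eta$. The last value follows from the Cauchy–Schwarz inequality and $1/e_0+1/(1-e_0)\le2/\eta$.

Let $h((d,z),\cdot)=h_d$, where the range of $h_1$ contains $(1,\infty)$ and the range of $h_0$ contains $(-\infty,-1)$. This includes Kato's squared, Kullback–Leibler, and power links with shift at most one.

Let $\mathcal P$ contain the laws with $V^*\ge1$ for which $\alpha_0$ is within $A\delta_\alpha$ of an $s_\alpha$-sparse function and $\gamma_0$ is within $\delta_\gamma$ of an $s_\gamma$-sparse function, in the models of Section 4.3. Put $\epsilon_\alpha^2=s_\alpha\log(2np)/n$ and $\epsilon_\gamma^2=s_\gamma\log(2np)/n$. Minimax risks are taken in the worst case over covariate spaces and dictionaries of size $p$, and the estimator knows the dictionary.

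**Theorem 5.1.** Fix $\kappa\in(0,1/2)$. Suppose that $p\ge n^\kappa$ and $4\le s_\alpha,s_\gamma\le p^{1/2-\kappa}$.

1. If $\delta_\alpha,\delta_\gamma,\epsilon_\alpha,\epsilon_\gamma\le\sqrt\eta$, the minimax root-mean-square error for $\theta_0$ has order
$$(n\eta)^{-1/2}+\mathcal E/\eta,$$
with constants depending only on $\kappa$. If the four errors are at most one, the same holds with constants depending also on $\eta$.
2. If $\delta_\alpha=0$ and $\epsilon_\alpha\le\sqrt\eta$, the minimax root-mean-square $L_2$ error for $\alpha_0$ has order $\epsilon_\alpha/\eta$.
3. Let $\delta_\alpha=\delta_\gamma=0$, fix $\eta$, and let $n\to\infty$. An estimator satisfying $\sqrt{N/V^*}(\hat\theta-\theta_0)\Rightarrow\mathcal N(0,1)$ along every sequence of dictionaries and laws in $\mathcal P$ exists if and only if (4) holds.

Appendix C contains the proof.

## 6 Discussion, Remarks, and Extensions

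**Boundedness.** We require a known bound on $\gamma_0$, which Kato's cross-fitted normality theorem does not. The noise needs only a bounded conditional variance in Theorem 4.1. The representer bound needs no assumption on the outcome, since the procedure can be run with $Y=0$. As in Kato's rate analysis, mean-square continuity excludes derivative functionals.

**Computation and tuning.** The estimator without design conditions takes exponential time, and we do not claim a polynomial-time estimator in that generality. Theorem 4.5 requires known radii and gives a rate without a limiting distribution.

**Range of the lower bound.** The upper bounds hold for all sparsity levels, but Theorem 5.1 assumes $s_\alpha,s_\gamma\le p^{1/2-\kappa}$. Outside this range, the exact logarithmic factor remains open. For a discrete covariate with $s\le n$ categories and fixed overlap, Zeng et al. (2024) give a root-mean-square lower bound of order $n^{-1/2}+s/(n\log n)$. Indicator dictionaries therefore rule out more than a logarithmic improvement in Corollary 4.3.

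## 7 Conclusion

Balance in the population makes the bias of an orthogonal score depend on the simpler nuisance function. For bounded nuisance functions, this yields adaptive rates for general linear functionals and efficient inference under (4). In the ATE models of Section 5, neither the rates nor condition (4) can be improved.

# Appendix

## A Proofs of Theorems 4.1 and 4.2

**Lemma A.1.** A model $\mathcal A$ with pseudodimension at most $d$ has at most $(2n^2+1)^d$ retained members. For each fixed $a^*\in\mathcal A$, with probability at least $1-\nu$, some retained member $a$ satisfies
$$\|a-a^*\|_{L_1(P_X)}\le C\{(d+1)\log(2n)+\log(1/\nu)\}/n.$$

*Proof.* The rounded vector is determined by the $2n^2$ indicators $\mathbb 1\{a(X_i)>l/n\}$ with $-n\le l<n$. Sauer's lemma gives the count.

Define $E_a=\{a>a^*+1/n\}\cup\{a\le a^*-1/n\}$. By Sauer's lemma, these sets select at most $(4n+1)^d$ subsets of any $2n$ points. We use the epsilon-net theorem (Blumer et al., 1989): if a class of sets selects at most $M$ subsets of any $2n$ points and $\varrho\ge8/n$, then the probability that some set of mass above $\varrho$ contains no sample point is at most $2M2^{-n\varrho/2}$.

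The member $a$ with the same rounded vector as $a^*$ satisfies $|a-a^*|<1/n$ on the sample, so $E_a$ contains no sample point. Outside the exceptional event, $\|a-a^*\|_{L_1}\le1/n+2\varrho$. Choose $\varrho\ge8/n$ so that the exceptional probability is at most $\nu$. ∎

**Proof of Theorem 4.1.** Choose $a^*\in\mathcal A$ and $c^*\in\mathcal G$ with errors at most $\delta_\alpha$ and $\delta_\gamma$. If an infimum is not attained, enlarge the corresponding $\delta$ and pass to the limit at the end. Let $\ell=1+\log(1/\nu)$.

Apply Lemma A.1 to both functions, and apply Theorem 3.1 conditionally on the first fold. Replacing $a$ by $a^*$ changes $\|a-\alpha_0\|^2$ by at most $4\|a-a^*\|_{L_1}$. It changes the inner-product term in (5) by at most $2\|a-a^*\|_{L_1}$. Hence, with probability at least $1-3\nu$,
$$r_\alpha^2+\Big|\frac1n\sum_t\langle\alpha_t-a^*,\gamma_t-\gamma_0\rangle\Big|\le\delta_\alpha^2+e_\alpha^2,\qquad e_\alpha^2=C\ell\epsilon_\alpha^2,\tag{8}$$
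and the symmetric inequality holds with $e_\gamma^2=C\ell\epsilon_\gamma^2$.

Set $R=\delta_\gamma+e_\gamma$, so that $r_\gamma\le R$. If $\delta_\alpha\le R$, then (8) gives
$$|\mathsf b|\le\delta_\alpha^2+e_\alpha^2+\delta_\alpha R\le e_\alpha^2+2\delta_\alpha R.$$
If $\delta_\alpha>R$, the Cauchy–Schwarz inequality gives
$$|\mathsf b|\le(\delta_\alpha+e_\alpha)R\le\delta_\alpha R+(e_\alpha^2+R^2)/2\le e_\alpha^2+2\delta_\alpha R.\tag{9}$$
Exchanging the two nuisance functions and taking the smaller bound yields $|\mathsf b|\le C\ell\mathcal E$. The estimator does not depend on $\nu$, so integrating the tails gives
$$\mathbb E\mathsf b^2\le C\mathcal E^2,\qquad\mathbb Er_\alpha^2\le\delta_\alpha^2+C\epsilon_\alpha^2,\qquad\mathbb Er_\gamma^2\le\delta_\gamma^2+C\epsilon_\gamma^2.\tag{10}$$
Jensen's inequality proves the representer bound.

Next, $\|\psi(\cdot;\alpha_t,\gamma_t)\|_{L_2}\le C_m+\sqrt5\|\alpha_t\|$, so $\|\bar\psi\|_{L_2}\le C_m+\sqrt5(C_m+r_\alpha)$. Applying (10) to the model $\{0\}$ gives $\mathbb Er_\alpha^2\le C_m^2+C\log(2n)/n$. Conditioning on the first two folds, we obtain
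$$\mathbb E(\hat\theta_1-\theta_0)^2\le C\{C_m^2/n+\log(2n)/n^2+\mathcal E^2\}.$$
The middle term is absorbed because $\mathcal E\ge\log(2n)/n$. Average over the rotations and restore the scale. ∎

**Proof of Theorem 4.2.** We have
$$\psi(W;\alpha_t,\gamma_t)-\psi(W;\alpha_0,\gamma_0)=m(W,\gamma_t-\gamma_0)+(\alpha_t-\alpha_0)(Y-\gamma_0)-\alpha_t(\gamma_t-\gamma_0).$$
Therefore $\|\bar\psi-\theta_0-\psi_0\|_{L_2}\le r_\alpha+2r_\gamma$, which is $o_P(1)$ in part 1 by (10). Also, $\mathsf b=o_P(n^{-1/2})$. Chebyshev's inequality, conditionally on the training folds, gives the expansion for each rotation. Lyapunov's theorem gives the normal limit.

By conditional Markov's inequality, the empirical second moment of $\bar\psi-\theta_0-\psi_0$ is $o_P(1)$. The law of large numbers for the uniformly integrable array $\psi_0^2$ then proves consistency of the variance.

In part 2, the evaluation scores are conditionally independent, identically distributed, and uniformly bounded, with mean $\theta_0-\mathsf b$. The conditional Berry–Esseen theorem, consistency of their sample variance, and $\sqrt n\,\mathsf b=o_P(1)$ prove the claim. ∎

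## B Proof of Theorem 4.5

### B.1 Extending Weights Beyond the Sample

Write $\mathbf X=(X_1,\dots,X_n)$, and let $\mathbf X^{i\to x}$ denote $\mathbf X$ with its $i$th entry replaced by $x$.

**Lemma B.1.** Let $\Gamma:\mathcal X^n\to[-1,1]^n$ satisfy $\sum_i\{\Gamma_i(\mathbf x)-\Gamma_i(\mathbf x')\}^2\le K$ whenever $\mathbf x$ and $\mathbf x'$ differ in one entry. Define
$$\tilde\gamma(x)=\frac1n\sum_i\Gamma_i(\mathbf X^{i\to x}).\tag{11}$$
For every fixed $f\in L_2(P_X)$,
$$\mathbb E\Big\{\frac1n\sum_if(X_i)\Gamma_i(\mathbf X)-\langle f,\tilde\gamma\rangle\Big\}^2\le\frac{(1+K)\|f\|^2}n.$$

*Proof.* Let $\Pi_i$ be the identity minus expectation over $X_i$, and write $f_i=f(X_i)$. The difference in braces equals $n^{-1}\sum_ig_i$ with $g_i=\Pi_i(f_i\Gamma_i)$. Clearly $\mathbb Eg_i^2\le\|f\|^2$.

The operators $\Pi_i$ are commuting orthogonal projections. For $i\ne j$, this gives
$$\mathbb E[g_ig_j]=\mathbb E[f_i(\Pi_j\Gamma_i)\,f_j(\Pi_i\Gamma_j)]\le\tfrac12\mathbb E[f_j^2(\Pi_j\Gamma_i)^2+f_i^2(\Pi_i\Gamma_j)^2].$$
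By Jensen's inequality, $\sum_i(\Pi_j\Gamma_i)^2\le K$ pointwise for each $j$. The off-diagonal terms therefore sum to at most $nK\|f\|^2$. ∎

### B.2 Construction

Use the levels $\mu=2^ln^{-1/2}\le1$, for $l=0,1,\dots$. For $\Gamma\in[-1,1]^n$, define
$$S_\mu(\Gamma)=\sup_f\big\{|P_n[f\Gamma]-P_n'[fY]|-2P_nf^2-P_n'f^2\big\}.$$
The supremum is over $f=0$ and all $f\in\mathcal A-\hat\alpha$ with $\epsilon(\mathcal A)^2\le\mu$. Let $\Gamma^\mu$ be the unique minimizer over $[-1,1]^n$ of
$$\mu P_n(\Gamma-\hat\gamma)^2+\{S_\mu(\Gamma)-3\mu\}_+.\tag{12}$$
Holding the second fold fixed, extend $\Gamma^\mu$ to a function $\tilde\gamma_\mu$ by (11). Define $\tilde\alpha_\mu$ symmetrically, using $\mathcal G-\hat\gamma$, the pilot $\hat\alpha$, and $m(W,f)$ in place of $fY$.

Set
$$\theta_\mu=P_n''\psi(\cdot;\tilde\alpha_\mu,\tilde\gamma_\mu),\qquad I_\mu=[\theta_\mu-8\mu,\ \theta_\mu+8\mu].$$
Find the smallest level $\hat\mu$ for which $[-1,1]\cap\bigcap_{\mu\ge\hat\mu}I_\mu$ is nonempty, and let $\tilde\theta$ be the midpoint of this set. If no such level exists, set $\tilde\theta=0$.

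### B.3 Properties of the Extensions

Let $\Omega$ be the event in Assumption 4.1. The following properties also hold for $\tilde\alpha_\mu$ by symmetry.

**Stability.** Since $|f|\le2$, replacing one first-fold point and its coordinate of $\Gamma$ changes $S_\mu$ by at most $12/n\le\mu$. For fixed $\Gamma$, replacing the point changes (12) by at most $16/n$. If $\Gamma,\Gamma'$ are the minimizers before and after the replacement, strong convexity gives
$$\frac{2\mu}n\sum_i(\Gamma_i-\Gamma_i')^2\le\frac{32}n.$$
Lemma B.1 applies conditionally on the second fold with $K=16/\mu$. For fixed $f$, it yields
$$\mathbb E|P_n[f\Gamma^\mu]-\langle f,\tilde\gamma_\mu\rangle|\le\sqrt{17}\,\|f\|n^{-1/4}\le C(\|f\|^2+n^{-1/2}).\tag{13}$$

**Balance and accuracy.** On $\Omega$, the inequality $|xy|\le x^2+y^2/4$ gives
$$S_\mu(\Gamma)\le\mu+\tfrac14P_n(\Gamma-\gamma_0)^2.\tag{14}$$
Thus the values of $\gamma_0$ satisfy $S_\mu\le2\mu$ on the observed design and on every design obtained by one replacement. On any design with this property, comparison with $\gamma_0$ in (12) gives
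$$P_n(\Gamma^\mu-\hat\gamma)^2\le P_n(\gamma_0-\hat\gamma)^2,\qquad S_\mu(\Gamma^\mu)\le7\mu.\tag{15}$$

Let $\Omega'$ be the event that the design has this property. For an independent $X\sim P_X$, the design $\mathbf X^{i\to X}$ has the same law as $\mathbf X$. Jensen's inequality in (11) therefore gives
$$\mathbb E[\mathbb 1_\Omega\|\tilde\gamma_\mu-\hat\gamma\|^2]\le\mathbb E[\mathbb 1_{\Omega'}P_n(\Gamma^\mu-\hat\gamma)^2]\le\|\hat\gamma-\gamma_0\|^2.$$
Consequently,
$$\mathbb E[\mathbb 1_\Omega\|\tilde\gamma_\mu-\gamma_0\|^2]\le4\|\hat\gamma-\gamma_0\|^2.\tag{16}$$

**An accurate pilot is unchanged.** Suppose that $\Omega$ holds and $P_n(\hat\gamma-\gamma_0)^2\le4\mu$. By (14), the values of $\hat\gamma$ satisfy $S_\mu\le3\mu$ after any one replacement. They make (12) zero on all these designs, so $\tilde\gamma_\mu=\hat\gamma$.

### B.4 Selection of the Level

By symmetry, assume that $\mathcal E=\epsilon_\alpha^2+\delta_\alpha R$ with $R=\delta_\gamma+\epsilon_\gamma$. Let $\bar{\mathcal E}=\mathcal E+n^{-1/2}$ and $M=C_1/\nu$, where $C_1$ is large and depends only on $C_0$.

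Let $\mu^*$ be the smallest level at least $M\bar{\mathcal E}$. If there is none, then $M\bar{\mathcal E}>1/2$, and the claim follows from $|\tilde\theta-\theta_0|\le2$.

We show that, on $\Omega$ and outside a further event of probability at most $C/M$,
$$|\theta_\mu-\theta_0|\le7\mu+\xi_\mu\quad\text{for all }\mu\ge\mu^*,\tag{17}$$
where $\xi_\mu\ge0$ and $\mathbb E\xi_\mu\le C\bar{\mathcal E}$. The sampling error on the third fold has expected absolute value at most $Cn^{-1/2}$. It remains to bound the bias (2).

*Case 1: $\delta_\alpha>R$.* The bias is at most $\|\tilde\alpha_\mu-\alpha_0\|\|\tilde\gamma_\mu-\gamma_0\|$. By (16) and the calculation in (9), its expectation on $\Omega$ is at most $C(\delta_\alpha+\epsilon_\alpha)R\le C\mathcal E$.

*Case 2: $\delta_\alpha\le R$.* Here $\delta_\alpha^2+\epsilon_\alpha^2\le\mathcal E$, so $\|\hat\alpha-\alpha_0\|^2\le C\mathcal E$. By Markov's inequality, $P_n(\hat\alpha-\alpha_0)^2\le4\mu^*$ outside an event of probability $C/M$. On the remaining part of $\Omega$, we have $\tilde\alpha_\mu=\hat\alpha$ for all $\mu\ge\mu^*$.

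The function $f=a-\hat\alpha$ enters $S_\mu$ at these levels and satisfies $\|f\|^2\le C\mathcal E$. By (15), the absolute bias is at most
$$7\mu+2P_nf^2+P_n'f^2+|P_n'[fY]-\langle f,\gamma_0\rangle|+|P_n[f\Gamma^\mu]-\langle f,\tilde\gamma_\mu\rangle|+\mathbb 1_\Omega\,\delta_\alpha\|\tilde\gamma_\mu-\gamma_0\|.$$
By (13) and (16), the terms after $7\mu$ have total expectation at most $C\bar{\mathcal E}$. This proves (17).

Since the levels are geometric,
$$\Pr(\xi_\mu>\mu\text{ for some }\mu\ge\mu^*)\le\sum_{\mu\ge\mu^*}C\bar{\mathcal E}/\mu\le C/M.$$
For sufficiently large $C_1$, with probability at least $1-2\nu$, every $I_\mu$ with $\mu\ge\mu^*$ contains $\theta_0\in[-1,1]$. Then $\hat\mu\le\mu^*$, and both $\tilde\theta$ and $\theta_0$ lie in $I_{\mu^*}$. Thus $|\tilde\theta-\theta_0|\le16\mu^*\le32M\bar{\mathcal E}$. ∎

## C Proof of Theorem 5.1

The upper bounds and the sufficiency in part 3 follow from Section 4. We prove the converse statements.

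**Construction.** Let $Z=(J,\xi_1,\dots,\xi_q)$, where $J$ is uniform on $\{1,\dots,k\}$ and the $\xi_l$ are independent uniform signs, independent of $J$. Draw $\omega=(l_j,\sigma_j)_{j\le k}$ uniformly from $(\{1,\dots,q\}\times\{-1,1\})^k$, and set $U_\omega=\sigma_J\xi_{l_J}$.

For $x,y\in[0,\sqrt\eta/2]$, let $a=x/(2\sqrt\eta)$ and $b=y/(2\sqrt\eta)$, so that $a,b\le1/4$. Define $P_\omega$ by
$$e_0=2\eta(1+aU_\omega),\qquad\gamma_0(1,Z)=\frac{bU_\omega}{1+aU_\omega},\qquad\gamma_0(0,Z)=0.$$
Let $P_*$ be the law with $a=b=0$, and let $\alpha_*$ be its representer.

All these laws satisfy the overlap condition and have $V^*\ge\frac89\mathbb E\alpha_0^2>1$. The ATE is zero under $P_*$. Under every $P_\omega$, it equals
$$-\frac{ab}{1-a^2}\le-\frac{xy}{4\eta}.\tag{18}$$

The difference $|\alpha_0-\alpha_*|$ is at most $2a/(3\eta)$ when $D=1$ and at most $32\eta a/3$ when $D=0$. Since $\Pr(D=1)=2\eta$ and $\eta\le1/4$, it follows that
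$$\|\alpha_0-\alpha_*\|\le x/\eta,\qquad\|\gamma_0\|\le y.\tag{19}$$

Use the dictionary consisting of $\mathbb 1\{D=d\}$ and $\mathbb 1\{D=d,J=j\}\xi_l$, padded with zeros. Any function of the sign $U_\omega$ is affine in $U_\omega$. By the range condition on the link, $\alpha_0$ is therefore $(2k+2)$-sparse and $\alpha_*$ is 2-sparse. The regression is $(k+1)$-sparse.

**Distance between the experiments.** The likelihood ratio is $dP_\omega/dP_*=1+U_\omega\zeta$, where
$$\zeta=D(a+bY)-(1-D)\frac{2\eta a}{1-2\eta}.$$
Under $P_*$, the variable $\zeta$ is independent of $Z$ and has mean zero. Its variance satisfies $v\le4\eta(a^2+b^2)=x^2+y^2$. Moreover,
$$\langle U_\omega,U_{\omega'}\rangle=\frac1k\sum_j\sigma_j\sigma_j'\mathbb 1\{l_j=l_j'\}.$$
The chi-square divergence of the uniform mixture of the $P_\omega^N$ from $P_*^N$ thus satisfies
$$1+\chi^2=\mathbb E_{\omega,\omega'}(1+v\langle U_\omega,U_{\omega'}\rangle)^N\le\Big\{1+\frac{\cosh(Nv/k)-1}q\Big\}^k\le\exp\Big(\frac kqe^{Nv/k}\Big).\tag{20}$$

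For $4\le s\le p^{1/2-\kappa}$, choose $k=\lfloor s/2\rfloor-1$ and $q=\lfloor(p-2)/(2k)\rfloor$. Then the dictionary has at most $p$ nonzero members, both nuisance functions are $s$-sparse, $k\ge s/5$, and $q/k\ge p/s^2\ge p^{2\kappa}$. Hence
$$N(x^2+y^2)\le\kappa s\log(p)/5\quad\Longrightarrow\quad\chi^2\le\exp(p^{-\kappa})-1.\tag{21}$$
In this case, the total variation distance is below $2/3$ and tends to zero as $p\to\infty$.

**Part 1.** Note that $\log(2np)\le(2+1/\kappa)\log p$. For a sufficiently small $c_1=c_1(\kappa)\le1/2$, consider four configurations.

| Construction | $x/c_1$ | $y/c_1$ |
|---|---|---|
| $s=\min(s_\alpha,s_\gamma)$ | $\min(\epsilon_\alpha,\epsilon_\gamma)$ | $\min(\epsilon_\alpha,\epsilon_\gamma)$ |
| $s=s_\gamma$ | $\min(\delta_\alpha,\epsilon_\gamma)$ | $\epsilon_\gamma$ |
| $s=s_\alpha$ | $\epsilon_\alpha$ | $\min(\delta_\gamma,\epsilon_\alpha)$ |
| $k=1$, $q$ sufficiently large | $\delta_\alpha$ | $\delta_\gamma$ |

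In the last row, the dictionary contains only the two treatment indicators, and (20) tends to one as $q\to\infty$. The other rows satisfy (21). In each row, a nuisance function either has the required sparsity or, by (19), is within its approximation budget of the corresponding function under $P_*$. All laws therefore belong to $\mathcal P$. Le Cam's two-hypothesis bound and (18) give a risk of at least a constant times $xy/\eta$.

Suppose that $\epsilon_\alpha\le\epsilon_\gamma$; the other ordering is symmetric.

- If $\delta_\alpha\le\epsilon_\gamma$, rows 1, 2, and 4 give the terms of the bound $\mathcal E\le\epsilon_\alpha^2+\delta_\alpha\epsilon_\gamma+\delta_\alpha\delta_\gamma$.
- If $\delta_\alpha>\epsilon_\gamma$, then $\mathcal E\le\epsilon_\gamma^2+2\delta_\alpha\delta_\gamma$, and rows 2 and 4 suffice.

For the parametric term, compare $P_*$ with the law having $e_0=2\eta$, $\gamma_0(0,\cdot)=0$, and $\gamma_0(1,\cdot)=b=1/(4\sqrt{n\eta})$. This is admissible because $\epsilon_\alpha^2\le\eta$ implies $n\eta\ge1$. Its ATE is $b$, and $1+\chi^2=(1+2\eta b^2)^N\le e^{3/8}$.

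If the four errors are only bounded by one, multiply $x$, $y$, and this last value of $b$ by $\sqrt\eta$.

**Part 2.** Take $s=s_\alpha$, $x=c_1\epsilon_\alpha$, and $y=0$. On the treated arm, $|\alpha_0-\alpha_*|\ge2a/(5\eta)$. Each alternative representer is thus at distance at least $x/(4\eta)$ from $\alpha_*$ in $L_2(P_*)$. The density ratio of $X$ between $P_\omega$ and $P_*$ lies in $[3/4,5/4]$, so the corresponding norms are equivalent. Apply (21) to the test that rejects when an estimator is farther than $x/(8\eta)$ from $\alpha_*$.

**Part 3.** If (4) fails, one of the following three cases holds along a subsequence. In each case, (21) makes the total variation distance tend to zero.

First, suppose that $\min(s_\alpha,s_\gamma)\log p\gtrsim\sqrt n$. Take $s=\min(s_\alpha,s_\gamma)$ and $x=y=c_2n^{-1/4}$ with $c_2$ small. The asserted normal limit gives $\Pr(\hat\theta>0)\to1/2$ under $P_*$. By (18) and boundedness of $V^*$, the limit superior under the mixture is below $1/2$. This is a contradiction.

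Second, suppose that $s_\gamma\log p\gtrsim n$. Take $s=s_\gamma$, $x=0$, and a small fixed $y>0$. The ATE is zero under both hypotheses, while $V^*$ differs between them by $b^2\{1-1/(2\eta)\}\ne0$. Thus $\sqrt N\hat\theta$ would have two different limits, which is impossible.

Third, suppose that $s_\alpha\log p\gtrsim n$. Take $s=s_\alpha$, $y=0$, and a small fixed $x>0$. The ATE is again zero. By strict convexity, $V^*=\mathbb E[1/e_0+1/(1-e_0)]$ exceeds its value under $P_*$ by a fixed amount, and the same contradiction follows. ∎

## D Related Work

**Rates beyond the product bound.** Athey, Imbens, and Wager (2018), Hirshberg and Wager (2021), and Gu et al. (2026) exploit a simple regression. Wang and Shah (2024) exploit a sparse propensity score, and Bradic, Wager, and Zhu (2019) give sparsity double robust conditions for the ATE. For generic linear functionals, Bradic et al. (2025) require either a sufficiently sparse regression or a product condition. The rate (3), and its attainability for the partial linear model with known budgets, are due to Gu (2026) and Hu and Simchi-Levi (2026).

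**Sequential prediction.** Choosing predictions that prevent a weighted collection of tests from growing is defensive forecasting (Vovk, Takemura, and Shafer, 2005). The polynomial $Q$ follows Catoni (2012). Population balance of a regression is called multiaccuracy (Kim, Ghorbani, and Zou, 2019), and Kern, Kim, and Zhou (2024) connect it to double robustness. Gupta et al. (2022) obtain such population guarantees by online-to-batch conversion, the idea behind (7). The step added here is the coupled family of tests that yields (5) and (6) for one score.

**Balancing programs and lower bounds.** Program (12) modifies the cross-sample program of Gu (2026). Leaving an adequate pilot unchanged also appears in Liu, Wang, and Wang (2023), and the selection of the level follows Lepski (1991). Lemma B.1 combines insertion of the test point into the design, as in Forster and Warmuth (2002), with a second-moment stability argument in the manner of Bousquet and Elisseeff (2002). Appendix C uses joint nuisance perturbations as in Robins et al. (2009), sparse mixtures as in Cai and Guo (2017), and the four configurations of Hu and Simchi-Levi (2026).
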